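# The index of a Bergman invariant subspace is its number of generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every shift-invariant subspace of index $n$ in $A^p_\alpha$ is generated by $n$ functions, for all $0<p<\infty$ and $\alpha>-1$. The same holds for every weight of bounded hyperbolic oscillation. Consequently, every index-one invariant subspace of $A^p$ is generated by its extremal function. We also extend Shimorin's strong approximation theorem for index-one subspaces to all $A^p_\alpha$ with $1<p<\infty$.

## 1. Introduction

On the unit disc $\mathbb D$, put $\rho(z)=1-|z|^2$, $\varphi_a(z)=(a-z)/(1-\bar az)$ and $dA=dx\,dy/\pi$. Call a Borel weight $\omega:\mathbb D\to(0,\infty)$ *admissible* if, for some constant $K$,
$$\omega(z)\le K\omega(w)\qquad\text{whenever }|\varphi_z(w)|\le 1/2.$$
For $0<p<\infty$, let $A^p(\omega)$ be the space of holomorphic functions in $L^p(\omega)=L^p(\mathbb D,\omega\,dA)$. The standard spaces are $A^p_\alpha=A^p(\rho^\alpha)$, $\alpha>-1$, and $A^p=A^p_0$.

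A closed subspace $M$ is *invariant* if $zM\subset M$. Its *index* is $\dim M/zM$. Every finite or countably infinite index occurs in the Bergman space [3, 15]. Write $[h_1,\dots,h_n]$ for the smallest invariant subspace containing $h_1,\dots,h_n$. It has index at most $n$. The converse is the basic question left by Beurling's theorem in this setting:

> Is every invariant subspace of index $n$ generated by $n$ functions? In particular, is every invariant subspace of index one cyclic?

For background, see [1, 9, 12].

### Previous results

Aleman, Richter and Sundberg [2] proved that every invariant subspace of $A^2$ is generated by $M\ominus zM$, so the answer there is yes. Shimorin [22, 23] extended this to $A^2_\alpha$ for $-1<\alpha\le1$. Related Hilbert spaces are treated in [20, 22].

For larger $\alpha$, the space $M\ominus zM$ need not generate $M$. This was shown by Hedenmalm and Zhu [14] for $\alpha>4$, by Hedenmalm and Perdomo [13] for $\alpha>\alpha_0\approx1.04$, and recently by Lin, Xu and Yu [18] for every $\alpha>1$. These examples do not exclude other generators.

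In the unweighted space $A^p$, the extremal function is known to generate $M$ when $M$ is zero-based or is already known to be cyclic [2, 9, 12]. To my knowledge, the question above was open for $p\ne2$, and for $p=2$ with $\alpha>1$, even for index one.

### New results

**Theorem A.** *Let $0<p<\infty$ and let $\omega$ be admissible. Every invariant subspace of $A^p(\omega)$ of finite index $n$ is generated by $n$ functions.*

By separability, the least number of generators therefore equals the index in all cases, with values in $\{0,1,\dots,\infty\}$. In particular, every zero-based invariant subspace of every $A^p_\alpha$ is cyclic.

An *extremal function* of $M\neq0$ maximizes $\operatorname{Re}f^{(k)}(0)$ over the unit ball of $M$, where $k$ is the order of the common zero of $M$ at $0$. A nonzero cyclic invariant subspace of $A^p$ has a unique extremal function and is generated by it ([2]; see also [12, Chapter 3]). Theorem A thus gives Beurling's theorem for $A^p$ in the following form.

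**Corollary B.** *For $0<p<\infty$, every invariant subspace of $A^p$ of index one is generated by its extremal function.*

Shimorin [21] proved that the index-one subspaces of $A^2$ are strong limits of subspaces defined by finitely many zeros. See [23] for the weights with $\alpha\le1$. Lin, Lu and Zu [17] recently proved the weak form of approximate spectral synthesis, which approximates only $M^\perp$, in all radially weighted Hilbert Bergman spaces. We obtain the strong form on the standard scale.

**Theorem C.** *Let $1<p<\infty$ and $\alpha>-1$. A nonzero invariant subspace $M\subset A^p_\alpha$ has index one if and only if there are subspaces $I_k$, each defined by finitely many zeros with multiplicities, such that:*

1. *every $f\in M$ is a norm limit of functions $f_k\in I_k$;*
2. *every weak limit of a subsequence of functions $f_k\in I_k$ belongs to $M$.*

For $p=2$, these conditions say that the orthogonal projections onto $I_k$ converge strongly to the projection onto $M$.

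### Method

We start from the central idea of DeSantis [7], which builds on [6, 22]. The Neumann series of a left inverse turns an analytic left-invertible operator of Fredholm index $-n$ into multiplication by $z$ on sections of a rank $n$ holomorphic bundle. The left inverse becomes division by $z$, so one can compute with Laurent series. Lemmas 2.2 and 2.3 adapt this idea to $A^p(\omega)$.

The 2018 version of [7] also asserts that the kernel of the Moore–Penrose inverse always generates. The examples with $\alpha>1$ contradict this, and we do not use it. Theorem A says that, for Bergman shifts, the kernel of a suitably chosen left inverse does generate.

To find the generators, we construct a Gaussian random section of the bundle whose covariance has bounded curvature on average (Section 3). We take $n$ independent copies and divide out the zeros of their determinant. The resulting $n$ functions almost surely generate $M$ (Section 4).

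We borrow the vortex equation from Bradlow [5] (compare Donaldson's Dirichlet problem [8]), a twisted $\bar\partial$ identity of the kind used by Berndtsson [4], and the scalar zero divisors that Luecking [19] introduced following Horowitz [16]. The versions we need are proved below.

## 2. The bundle model

We write $\Delta=\partial\bar\partial$, $\mathbb D_r=\{|z|<r\}$, and $dm$ for normalized arc length on $\mathbb T$. The letter $K$ denotes constants that may change. Throughout Sections 2–4, $M\subset A^p(\omega)$ is invariant and has index $n$, with $1\le n<\infty$. (Index zero forces $M=0$.)

The weight is bounded above and below on compact sets. Hence norm convergence implies locally uniform convergence. By the maximum principle, multiplication by $z-\lambda$ is bounded below, locally uniformly in $\lambda\in\mathbb D$. Montel's theorem and dominated convergence give:

**(D)** If $N$ is a closed subspace, $f_j\in N$ and $|f_j|\le F\in L^p(\omega)$, then a subsequence converges in norm to an element of $N$.

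Applying (D) to Fejér means shows that invariant subspaces are $H^\infty$-modules.

A *row in $N$* is a finite or infinite sequence $\mathbf f=(f_1,f_2,\dots)$ in $N$ such that
$$|\mathbf f|:=\Big(\sum_j|f_j|^2\Big)^{1/2}\in L^p(\omega).$$
It defines a bounded map $x\mapsto\mathbf fx$ from $\ell^2$ into $N$. A *majorant* is a smooth positive function $F\in L^p(\omega)$ with
$$|\partial\log F|\le K\rho^{-1},\qquad \Delta\log F\le K\rho^{-2}.$$

**Lemma 2.1.** *Every nonzero row $\mathbf f$ satisfies $|\mathbf f|\le F$ for some majorant $F$.*

*Proof.* Put $\kappa(z,w)=1-|\varphi_z(w)|^2$ and $d\mu=\rho^{-2}dA$. The weight $\omega\rho^2$ is admissible. Chaining along a hyperbolic geodesic gives $b>0$ such that
$$(\omega\rho^2)(z)\le K\kappa(z,w)^{-b}(\omega\rho^2)(w).$$
Define
$$F(z)^p=(b+1)\int|\mathbf f(w)|^p\kappa(z,w)^{b+2}\,d\mu(w).$$
The sub-mean-value inequality for $|\mathbf f\circ\varphi_z|^p$ gives $F\ge|\mathbf f|$. Since $\int\kappa(z,w)^2d\mu(z)=1$, Fubini's theorem gives $F\in L^p(\omega)$. Thus $F$ is finite at some point, and hence everywhere. The derivative bounds follow by differentiating under the integral, using $|\partial_z\log\kappa|\le\rho(z)^{-1}$ and $\Delta_z\log\kappa=-\rho(z)^{-2}$. ∎

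If $\Delta v\le c\rho^{-2}$ near $\varphi_z(\overline{\mathbb D_t})$, then $v\circ\varphi_z+c\log\rho$ is superharmonic near $\overline{\mathbb D_t}$. Therefore
$$\int_{\mathbb T}v(\varphi_z(t\zeta))\,dm(\zeta)\le v(z)+c\log\frac1{1-t^2}.\tag{2.1}$$

**Lemma 2.2.** *There is a continuous linear map $f\mapsto\hat f$ from $M$ to $\operatorname{Hol}(\mathbb D,\mathbb C^n)$ such that, for each $\lambda\in\mathbb D$, the map $f\mapsto\hat f(\lambda)$ is onto and has kernel $(z-\lambda)M$. Moreover, $\widehat{\phi f}=\phi\hat f$ for $\phi\in H^\infty$, and there is a holomorphic $1\times n$ matrix function $\ell$ with $f=\ell\hat f$ for all $f\in M$.*

*Proof.* Let $T$ be multiplication by $z$ on $M$, and suppose that $(T-\lambda)M$ has codimension $n$. In the quotient, choose $n$ unit vectors maximizing the modulus of their determinant. Their coordinate functionals have norm one, also when $p<1$. Lift these vectors to vectors of norm at most $2$, and let $\mathcal E$ be their span. The projection $P$ onto $\mathcal E$ along $(T-\lambda)M$ then has norm at most $K(n,p)$.

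The operator $L=(T-\lambda)^{-1}(I-P)$ is a left inverse of $T-\lambda$. For $|\zeta-\lambda|<\|L\|^{-1}$, put
$$\gamma(\zeta)=P\big(I-(\zeta-\lambda)L\big)^{-1}.$$
Direct multiplication gives
$$\gamma(\zeta)|_{\mathcal E}=I,\qquad \gamma(\zeta)(T-\zeta)=0,\qquad I-\gamma(\zeta)=(T-\zeta)L\big(I-(\zeta-\lambda)L\big)^{-1}.$$
So $\gamma(\zeta)$ maps $M$ onto $\mathcal E$ with kernel $(T-\zeta)M$. The radius $\|L\|^{-1}$ is bounded below when $\lambda$ stays in a compact set. The set of points where the codimension is $n$ is therefore open and closed, and equals $\mathbb D$.

The maps $\gamma$ are local trivializations of a holomorphic vector bundle with fibres $M/(T-\zeta)M$. Every holomorphic vector bundle on the disc is trivial [10, Theorem 30.4]. Fix a global trivialization, and let $\hat f(\zeta)$ be the class of $f$.

The module property holds because $(\phi-\phi(\lambda))f\in(z-\lambda)M$. Evaluation at $\lambda$ vanishes on $(z-\lambda)M$, and so defines $\ell(\lambda)$. Testing on a basis of $\mathcal E$ shows that $\ell$ is holomorphic. ∎

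For a row $\mathbf f$ in $M$, let $\hat{\mathbf f}(z):\ell^2\to\mathbb C^n$ be the holomorphic operator function with columns $\hat f_j(z)$.

Call an invariant subspace $N\subset M$ *saturated* if $f\in N$ and $\hat f(\lambda)=0$ imply $f/(z-\lambda)\in N$. The space $M$ itself is saturated. Put
$$\delta_r(z)=\left(\frac{1-r^2}{\big|r^2-|z|^2\big|}\right)^{1/2}.$$
Note that $\delta_r\to0$ locally uniformly as $r\to1$.

**Lemma 2.3.** *Let $N\subset M$ be saturated, let $\mathbf f$ be a row in $N$, and let $F\ge|\mathbf f|$ be a majorant. Let $1/2<r<1$. Let $X$ be meromorphic near $\overline{\mathbb D_r}$, with values in the bounded operators between (finite or infinite) $\ell^2$ spaces. Suppose that $\hat{\mathbf f}X$ is holomorphic there, and that*
$$\|X\|\le A\ \text{ on }|z|=r,\qquad |\mathbf fX|\le AF\ \text{ on }\mathbb D_r.$$
*Then there is a row $\mathbf g$ in $N$ with*
$$|\mathbf g|\le K_FAF\ \text{ on }\mathbb D,\qquad \|\hat{\mathbf g}-\hat{\mathbf f}X\|\le A\delta_r\|\hat{\mathbf f}\|\ \text{ on }\mathbb D_r.$$
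*The constant $K_F$ depends only on $F$.*

*Proof.* Write $X=X_-+X_+$, where $X_-$ is the sum of the principal parts in $\mathbb D_r$. Set
$$\tilde X(z)=X_-(z)+X_+(r^2z),\qquad \mathbf g=\mathbf f\tilde X.$$
Choose a polynomial $q$, with all its zeros in $\mathbb D_r$, such that $q\tilde X$ is holomorphic near $\overline{\mathbb D}$. If $x$ is a column of $\tilde X$, expanding $qx$ in its Taylor series shows that $\mathbf f(qx)\in N$, with transform $q\hat{\mathbf f}x$. Since $\hat{\mathbf f}x$ is holomorphic on $\mathbb D$, saturation lets us divide out the linear factors of $q$ one at a time. So the entries of $\mathbf g$ lie in $N$, and $\hat{\mathbf g}=\hat{\mathbf f}\tilde X$.

By Cauchy's formula, with $w=z\bar\zeta/r$,
$$\int_{\mathbb T}X(r\zeta)\frac{(1-r^2)w}{(1-w)(1-r^2w)}\,dm(\zeta)=\begin{cases}X(z)-\tilde X(z),&|z|<r,\\-\tilde X(z),&r<|z|<1.\end{cases}$$
We have
$$\int_{\mathbb T}\frac{dm}{|1-w|^{2}}=\frac{r^2}{\big|r^2-|z|^2\big|},\qquad \int_{\mathbb T}\frac{dm}{|1-r^2w|^{2}}\le\frac1{1-r^2}.$$
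By the Cauchy–Schwarz inequality, the Cauchy integral above has norm at most $A\delta_r(z)$. This proves the second estimate of the lemma, and gives $|\mathbf g|\le AF(1+\delta_r)$ on $\mathbb D$.

Where $\big||z|-r\big|\ge(1-r)/4$, the function $\delta_r$ is bounded by an absolute constant. At any other point $z$, average the subharmonic function $\log|\mathbf g|$ over the disc of radius $(1-r)/4$ about $z$. On that disc $\log F\le\log F(z)+K$, and the mean of $\log(1+\delta_r)$ is bounded by an absolute constant. This proves the first estimate. ∎

## 3. A row with controlled curvature

Fix a sequence $(f_j)$ with dense linear span in $M$, scaled so that $\sum_j\|f_j\|^{\min(1,p)}<\infty$. Then $\mathbf f=(f_j)$ is a row. Fix a majorant $F\ge|\mathbf f|$ and a number $\tau>0$ with
$$\Delta\log F^2\le\tfrac12\tau\rho^{-2}.$$
Each $\hat{\mathbf f}(z)$ is onto, so $W_0=\hat{\mathbf f}\hat{\mathbf f}^*$ is a smooth positive definite $n\times n$ matrix function. Also $\ell W_0\ell^*=|\mathbf f|^2$.

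For a smooth positive definite matrix function $W$, define its curvature by
$$R(W)=\Delta W-W_zW^{-1}W_{\bar z}.$$
Then
$$\bar\partial(W_zW^{-1})=R(W)W^{-1},\qquad \Delta\log\det W=\operatorname{tr}\big(R(W)W^{-1}\big).\tag{3.1}$$

Let $e$ be a holomorphic $1\times n$ function, and put $q=eWe^*$ and $b=e'+eW_zW^{-1}$. Then $q_z=bWe^*$ and $\Delta q=bWb^*+eR(W)e^*$. By the Cauchy–Schwarz inequality, wherever $q>0$,
$$\Delta\log q\ge\frac{eR(W)e^*}{q},\qquad\text{with equality at points where }b=0.\tag{3.2}$$

We first enlarge $W_0$ so that its curvature becomes bounded, while retaining domination by $F$.

**Lemma 3.1.** *For each $0<r<1$ there is a smooth positive definite $W$ on $\overline{\mathbb D_r}$, equal to $W_0$ on $|z|=r$, such that*
$$W\ge W_0,\qquad 0\le R(W)\le\tau\rho^{-2}W,\qquad \ell W\ell^*\le2F^2.$$

*Proof.* For $0\le t\le1$, put $V_t(z)=W_0(tz)$ and consider the problem
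$$R(W)=\tau\rho^{-2}(W-V_t)\ \text{ in }\mathbb D_r,\qquad W=V_t\ \text{ on }|z|=r.\tag{3.3}$$

*A priori bounds.* Let $W$ be a smooth positive definite solution. We claim that $W\ge V_t$. Otherwise the ratio $eV_te^*/eWe^*$, taken over all points and all nonzero row vectors $e$, has a maximum $c>1$, attained at an interior point. Extend a maximizing vector holomorphically so that $b=0$ at that point. There (3.2) gives
$$\Delta\log(eWe^*)=\tau\rho^{-2}(1-c)<0.$$
Since $\log(eV_te^*)$ is subharmonic, this contradicts maximality.

It follows that $R(W)\ge0$, and so $\Delta W\ge0$. Thus $V_t\le W\le U_t$, where $U_t$ is the harmonic extension of the boundary values of $V_t$. These inequalities bound $W$ and $W^{-1}$ on $\overline{\mathbb D_r}$, and bound $\nabla W$ on the boundary, uniformly in $t$.

By (3.1) and (3.3), $\bar\partial(W_zW^{-1})$ is uniformly bounded. Subtracting its Cauchy transform from $W_zW^{-1}$ leaves a holomorphic function with uniformly bounded boundary values. The maximum principle now gives a bound on $\|W\|_{C^1}$ independent of $t$.

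*Existence.* In the real Banach space of Hermitian matrix functions of class $C^1(\overline{\mathbb D_r})$, let
$$\mathcal U=\{W:\ W>\varepsilon I,\ \|W\|_{C^1}<1/\varepsilon\}.$$
For $W\in\overline{\mathcal U}$, let $\mathcal T_tW$ be the solution $Y$ of the linear problem
$$(\Delta-\tau\rho^{-2})Y=W_zW^{-1}W_{\bar z}-\tau\rho^{-2}V_t,\qquad Y=V_t\ \text{ on }|z|=r.$$
By the standard $L^q$ and Schauder estimates [11, Chapters 6 and 9], $\mathcal T$ is a continuous compact homotopy, and its fixed points are smooth solutions of (3.3). For small $\varepsilon$, the a priori bounds place all such solutions inside $\mathcal U$.

At $t=0$ we have $V_0=U_0$, so the only fixed point is the constant $V_0$. The derivative of $\mathcal T_0$ vanishes there, because the nonlinear term is quadratic in $\nabla W$. The Leray–Schauder degree of $I-\mathcal T_t$ on $\mathcal U$ is therefore $1$. Hence (3.3) has a solution for $t=1$. It satisfies the first two assertions.

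*Domination.* Put $q=\ell W\ell^*$. On the boundary, $q\le F^2$. If the maximum of $q/F^2$ exceeded $2$, then at an interior maximum point (3.2) would give
$$\tfrac12\tau\rho^{-2}\ge\Delta\log F^2\ge\Delta\log q\ge\tau\rho^{-2}\big(1-|\mathbf f|^2/q\big)>\tfrac12\tau\rho^{-2}.$$
This is impossible. ∎

Next we show that such a matrix function is comparable to the Gram matrix of holomorphic sections.

**Lemma 3.2.** *Let $W$ be smooth and positive definite on $\overline{\mathbb D}$, with $0\le R(W)\le\tau\rho^{-2}W$. There is a holomorphic operator function $\Theta(z):\ell^2\to\mathbb C^n$ on $\mathbb D$ such that*
$$(1+\tau)^{-1}W\le\Theta\Theta^*\le(1+\tau)W.$$

*Proof.* In this proof, $\langle s,t\rangle=t^*W^{-1}s$ and $|s|^2=\langle s,s\rangle$. Put
$$D=\partial-W_zW^{-1},\qquad \Omega=R(W)W^{-1}.$$
For this inner product, $\Omega$ is self-adjoint and $0\le\Omega\le\tau\rho^{-2}$. We have
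$$\partial\langle s,t\rangle=\langle Ds,t\rangle+\langle s,\bar\partial t\rangle,\qquad D\bar\partial-\bar\partial D=\Omega.$$
Consequently, for smooth $w$ and holomorphic $s$,
$$\Delta|w|^2=|\bar\partial w|^2-|Dw|^2+\langle\Omega w,w\rangle+2\operatorname{Re}\bar\partial\langle Dw,w\rangle,\tag{3.4}$$
$$\Delta|s|^2=|Ds|^2-\langle\Omega s,s\rangle.\tag{3.5}$$

Give $H^2(\mathbb C^n)$ the equivalent norm
$$\|s\|_W^2=\int_{\mathbb T}|s|^2dm+\int_{\mathbb D}\rho\langle\Omega s,s\rangle\,dA,$$
and let $k(z,w)$ be its matrix reproducing kernel. Multiplication by $z$ is contractive. Hence $(1-z\bar w)k(z,w)$ is a positive kernel, and equals $\Theta(z)\Theta(w)^*$ for some holomorphic $\Theta$.

The hypotheses are Möbius invariant, and $s\mapsto(\varphi_\lambda')^{1/2}\,s\circ\varphi_\lambda$ is unitary from the space for $W$ onto the space for $W\circ\varphi_\lambda$. It therefore suffices to prove
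$$(1+\tau)^{-1}W(0)\le k(0,0)\le(1+\tau)W(0).$$

*Upper bound.* Green's formula reads $\int\rho\,\Delta v\,dA=\int_{\mathbb T}v\,dm-\int v\,dA$. With (3.5), it gives $\int|s|^2dA\le\|s\|_W^2$ for polynomials $s$. Formula (3.5) also gives $\Delta\log|s|^2\ge-\tau\rho^{-2}$, so $|s|^2\rho^{-\tau}$ is subharmonic. Averaging it against $(1+\tau)\rho^\tau dA$ yields
$$|s(0)|^2\le(1+\tau)\|s\|_W^2.$$
This is the upper bound.

*Lower bound.* Fix $e\in\mathbb C^n$, and let $s$ represent the functional $t\mapsto\langle t(0),e\rangle$. Thus
$$\langle t(0),e\rangle=\int_{\mathbb T}\langle t,s\rangle\,dm+\int\rho\langle t,\Omega s\rangle\,dA.\tag{3.6}$$
We must show that $e^*W(0)^{-1}e\le(1+\tau)\|s\|_W^2$.

Since $s\in H^2$, we have $s=O(\rho^{-1/2})$ and $s'=O(\rho^{-3/2})$. So $\rho s$ is Hölder continuous on $\overline{\mathbb D}$ and vanishes on $\mathbb T$. A Cauchy transform therefore gives $y_1\in C^1(\overline{\mathbb D})$ with
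$$\partial y_1=-\bar z\rho W^{-1}\Omega s.$$
For a polynomial $t$, the Cauchy–Pompeiu formula applied to $y_1^*t$ gives
$$y_1(0)^*t(0)=\int_{\mathbb T}y_1^*t\,dm+\int\rho\langle t,\Omega s\rangle\,dA.$$
Subtracting this from (3.6), we see that $W^{-1}s-y_1$ is, on $\mathbb T$, the boundary function of a conjugate-analytic $y_2\in\overline{H^2}$ with $y_2(0)=W(0)^{-1}e-y_1(0)$. Since $D(Wy)=W\partial y$, the function $w=W(y_1+y_2)$ satisfies
$$w(0)=e,\qquad w=s\ \text{ on }\mathbb T,\qquad Dw=-\bar z\rho\,\Omega s.$$

Put $\beta=\log|z|^{-2}$. Multiply (3.4) by $\beta$, integrate by parts, and discard the term $|\bar\partial w|^2$. This gives
$$|w(0)|^2\le\int_{\mathbb T}|w|^2dm+\int\Big(\beta|Dw|^2-\beta\langle\Omega w,w\rangle-2\operatorname{Re}\frac{\langle Dw,w\rangle}{\bar z}\Big)dA$$
for smooth functions, and by density for functions in $C^1(\overline{\mathbb D})$. It also holds for our $w$: replace $y_2(z)$ by $y_2(\sigma z)$, which leaves $Dw$ unchanged, and let $\sigma\uparrow1$.

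Since $|z|^2\beta\le\rho\le\beta$, we have $\beta|Dw|^2\le\tau\rho\langle\Omega s,s\rangle$ and
$$-2\operatorname{Re}\frac{\langle Dw,w\rangle}{\bar z}=2\rho\operatorname{Re}\langle\Omega s,w\rangle\le\rho\langle\Omega s,s\rangle+\beta\langle\Omega w,w\rangle.$$
Hence $|w(0)|^2\le(1+\tau)\|s\|_W^2$, as required. ∎

We now realize these sections inside $M$. From here on, $|\cdot|$ again denotes the Euclidean norm.

**Proposition 3.3.** *There is a row $\mathbf g$ in $M$ with $|\mathbf g|\le KF$ such that $\Gamma=\hat{\mathbf g}\hat{\mathbf g}^*$ satisfies $\Gamma\ge(1+\tau)^{-1}W_0$ and*
$$\int_{\mathbb T}\log\det\Gamma(\varphi_z(t\zeta))\,dm(\zeta)\le\log\det\Gamma(z)+K+K\log\frac1{1-t^2}\tag{3.7}$$
*for all $z\in\mathbb D$ and $0<t<1$.*

*Proof.* For $3/4<r<1$, let $W_r$ be given by Lemma 3.1. Lemma 3.2 applies to $W_r(rz)$. After rescaling, we obtain a holomorphic $\Theta_r$ on $\mathbb D_r$ with
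$$(1+\tau)^{-1}W_r\le\Theta_r\Theta_r^*\le(1+\tau)W_r.\tag{3.8}$$

Choose $r'\in(r^2,r)$ such that $W_r\le2W_0$ on $|z|=r'$. On this circle, the Moore–Penrose inverse $\hat{\mathbf f}^\dagger=\hat{\mathbf f}^*W_0^{-1}$ satisfies
$$\|\hat{\mathbf f}^\dagger\Theta_r\|^2=\|W_0^{-1/2}\Theta_r\|^2\le2(1+\tau).$$
Approximate $\hat{\mathbf f}^*$ uniformly on the circle by a Laurent polynomial $Q$, and put
$$X=Q(\hat{\mathbf f}Q)^{-1}\Theta_r.$$
If the approximation is close enough, then $X$ is meromorphic near $\overline{\mathbb D_{r'}}$ and $\|X\|\le A:=2\sqrt{1+\tau}$ on the circle. Also $\hat{\mathbf f}X=\Theta_r$, and $|\mathbf fX|=|\ell\Theta_r|\le AF$.

Lemma 2.3, with $N=M$, now gives rows $\mathbf g_r$ in $M$ with $|\mathbf g_r|\le KF$, where $K$ is independent of $r$. Moreover, $\hat{\mathbf g}_r-\Theta_r\to0$ locally uniformly as $r\to1$.

The kernels $\hat{\mathbf g}_r(z)\hat{\mathbf g}_r(w)^*$ are locally uniformly bounded. Along a sequence $r\to1$, they converge locally uniformly to a positive kernel $\Gamma(z,w)$. Put $\Gamma(z)=\Gamma(z,z)$. The lower bound for $\Gamma$ follows from (3.8).

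By (3.1), $\Delta\log\det W_r\le n\tau\rho^{-2}$. By (3.8), $\log\det(\Theta_r\Theta_r^*)$ differs from $\log\det W_r$ by at most $n\log(1+\tau)$. Applying (2.1) and passing to the limit proves (3.7).

Let $\mathcal Y$ be the reproducing kernel Hilbert space of $\Gamma(z,w)$. For a finite sum $y=\sum_i\Gamma(\cdot,w_i)c_i$, put $x_r=\sum_i\hat{\mathbf g}_r(w_i)^*c_i$. Then $|x_r|\to\|y\|_{\mathcal Y}$ and $\hat{\mathbf g}_rx_r\to y$ pointwise. By (D), there is $g\in M$ with
$$\hat g=y,\qquad |g|=|\ell y|\le K\|y\|_{\mathcal Y}F.$$
By density and (D), the same holds for every $y\in\mathcal Y$.

Take an orthonormal basis $(y_k)$ of $\mathcal Y$ and put $g_k=\ell y_k$. Then $\sum_k\hat g_k\hat g_k^*=\Gamma$. Finally, $|\mathbf g(z)|$ is the norm of the functional $y\mapsto\ell(z)y(z)$, which is at most $KF(z)$. ∎

## 4. Proof of Theorem A

Let $\xi_{ki}$ be independent standard complex Gaussian variables, and put
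$$H=(h_1,\dots,h_n),\qquad h_i=\sum_k\xi_{ki}g_k.$$
For a finite set $S$ of indices,
$$\mathbb E\Big\|\sum_{k\in S}\xi_{ki}g_k\Big\|^p=c_p\int\Big(\sum_{k\in S}|g_k|^2\Big)^{p/2}\omega\,dA.$$
So the series converge in $p$-th mean, and $H\in M^n$ almost surely.

For each fixed $z$, the $n\times n$ matrix
$$G(z)=\Gamma(z)^{-1/2}\hat H(z)$$
has independent standard complex Gaussian entries. Thus $|\det G(z)|^2$ is distributed as a product of independent Gamma variables of shapes $1,\dots,n$. The norm of each row of $G(z)^{-1}$ is distributed as $1/|\xi_{11}|$. Put
$$u=\log|\det G|,\qquad \chi=\log^+(|H|/F).$$
These facts, together with $|\mathbf g|\le KF$, give
$$\sup_{z\in\mathbb D}\mathbb E\Big(e^{|u(z)|}+e^{3p\chi(z)}+\|G(z)^{-1}\|\Big)<\infty.\tag{4.1}$$

### 4.1. Removing the zeros of the determinant

**Lemma 4.1.** *Almost surely there is $H_0\in M^n$ such that $\hat H_0(z)$ is invertible for every $z\in\mathbb D$ and the entries of $H$ lie in $[H_0]$.*

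*Proof.* Put $d=\det\hat H$. Almost surely, $d(0)\ne0$ and $u,\chi\in L^2(dA)$. List the zeros of $d$, with multiplicity, as $a_1,a_2,\dots$.

*Step 1: counting the zeros.* Let
$$Bv(z)=\int v\circ\varphi_z\,dA$$
be the Berezin transform. It is bounded on $L^2(dA)$ [12, Chapter 2], and each $B^jv(z)$ is the mean of $v$ with respect to a probability measure. Put
$$\eta(s)=\log\frac1s-\frac{1-s^2}2=\int_s^12t\log\frac ts\,dt,\qquad \Lambda(z)=\sum_i\eta(|\varphi_{a_i}(z)|).$$
We have $\log|d|=u+\frac12\log\det\Gamma$. Apply Jensen's formula to $d\circ\varphi_z$ on the circle of radius $t$, use (3.7), and integrate against $2t\,dt$. This gives
$$\Lambda(z)\le Bu(z)-u(z)+K\qquad\text{whenever }d(z)\ne0.\tag{4.2}$$
Since $\eta(s)\ge(1-s^2)^2/4$, taking $z=0$ shows that $\sum_i(1-|a_i|)^2<\infty$.

*Step 2: dividing out finitely many zeros.* For $a\ne0$, define
$$\psi_a(z)=(1-w)e^{w+\eta(|a|)},\qquad w=\frac{1-|a|^2}{1-\bar az}.$$
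The function $\psi_a/(z-a)$ is invertible in $H^\infty$. As $|a|\to1$,
$$\psi_a=1+O\big((1-|a|)^2\big)\quad\text{locally uniformly}.\tag{4.3}$$
Also, since $1-w=\bar a\varphi_a(z)$,
$$\log|\psi_a(z)|=\log|\varphi_a(z)|+\frac{(1-|a|^2)(1-|az|^2)}{2|1-\bar az|^2}\ge-\eta(|\varphi_a(z)|).\tag{4.4}$$

Fix $J$. We remove $a_J,a_{J-1},\dots,a_1$, in that order. Start with $H_{J,J}=H$. Suppose that $H_{J,k}\in M^n$ has been constructed, with
$$\det\hat H_{J,k}=d\Big/\prod_{k<i\le J}\psi_{a_i}.\tag{4.5}$$
If $k\ge1$, this determinant vanishes at $a_k$. Choose a rank-one orthogonal projection $P_{J,k}$ on $\mathbb C^n$ with $\hat H_{J,k}(a_k)P_{J,k}=0$, and set
$$H_{J,k-1}=H_{J,k}\big(I-P_{J,k}+\psi_{a_k}^{-1}P_{J,k}\big).\tag{4.6}$$
By Lemma 2.2 this row belongs to $M^n$, and (4.5) persists. If $d$ has only finitely many zeros, this process proves the lemma. Assume from now on that it has infinitely many.

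*Step 3: a common bound.* By (4.4), the matrix factor in (4.6) has norm at most $\exp\eta(|\varphi_{a_k}|)$. By (4.2), the subharmonic function $v=\log|H_{J,k}|$ therefore satisfies
$$v\le\log F+\chi+Bu-u+K\quad\text{a.e.}$$
Subharmonicity gives $v\le Bv$. We also have $\log F\in L^2(dA)$, and $B\log F\le\log F+K$ by (2.1). Applying $B$ repeatedly, we obtain
$$v\le\log F+B^j\chi+B^{j+1}u-B^ju+K_j\qquad(j\ge1).$$

Fix an integer $\nu\ge3p$ and average these inequalities over $j=1,\dots,\nu$. The terms involving $u$ telescope, and we get
$$|H_{J,k}|\le KFe^V,\qquad V=\frac1\nu\sum_{j=1}^\nu B^j\chi+\frac{B^{\nu+1}u-Bu}{\nu}.\tag{4.7}$$
Here neither $K$ nor $V$ depends on $J$ or $k$.

Hölder's inequality with three factors, followed by Jensen's inequality for the averaging operators, gives
$$\mathbb Ee^{pV(z)}\le\Big(\sup_\zeta\mathbb Ee^{3p\chi(\zeta)}\Big)^{1/3}\Big(\sup_\zeta\mathbb Ee^{|u(\zeta)|}\Big)^{2/3}.$$
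By (4.1) and Fubini's theorem, $Fe^V\in L^p(\omega)$ almost surely.

*Step 4: passing to the limit.* By (4.7), (D) and a diagonal argument, there is a sequence $J\to\infty$ along which $P_{J,k}\to P_k$ and $H_{J,k}\to H_k$ in $M^n$, for every $k$. By (4.3) and (4.5),
$$\det\hat H_0=d\Big/\prod_i\psi_{a_i},$$
which has no zeros. By (4.6),
$$H_k=H_{k-1}(I-P_k+\psi_{a_k}P_k).$$
So the entries of every $H_k$ lie in $[H_0]$.

On any compact set, for large $k$, formulas (4.3) and (4.6) give
$$|H_{J,k}-H|\le K\sum_{i>k}(1-|a_i|)^2,$$
uniformly in $J\ge k$. Hence $H_k\to H$ locally uniformly. By (4.7) and (D), the entries of $H$ lie in $[H_0]$. ∎

### 4.2. The row $H_0$ generates $M$

By (4.1) and Fatou's lemma, almost surely there is a sequence of radii $r\to1$ along which
$$\sup_r\int_{\mathbb T}\|G(r\zeta)^{-1}\|\,dm(\zeta)<\infty.\tag{4.8}$$
Fix a sample for which both (4.8) and Lemma 4.1 hold, and put $N=[H_0]\subset M$. A pole on a circle is not integrable, so $\hat H^{-1}$ has no poles on these circles.

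**The subspace $N$ is saturated.** For $\lambda\in\mathbb D$, the space $(z-\lambda)N+H_0\mathbb C^n$ is closed and contains all polynomial multiples of the entries of $H_0$. So it equals $N$. Write $f\in N$ as $f=(z-\lambda)g+H_0c$, with $g\in N$. If $\hat f(\lambda)=0$, then $\hat H_0(\lambda)c=0$. Hence $c=0$ and $f/(z-\lambda)\in N$.

**Every entry $f=f_j$ of the original row $\mathbf f$ lies in $N$.** Put $x=\hat H^{-1}\hat f$. Since $\hat f\hat f^*\le W_0\le(1+\tau)\Gamma$, we have $|x|\le\sqrt{1+\tau}\,\|G^{-1}\|$. By (4.8), there is $c<\infty$ such that
$$\int_{\mathbb T}|x(r\zeta)|\,dm(\zeta)\le c$$
along our sequence of radii.

Fix $0<\varepsilon<1$. Let $O_r$ be the outer function on $\mathbb D_r$ with $O_r(0)>0$ and boundary modulus $(1+\varepsilon^2|x|^2)^{-1/2}$. This modulus is positive and real analytic, so $O_r$ extends holomorphically across the circle. Moreover,
$$|O_r|\le1\ \text{ on }\mathbb D_r,\qquad O_r(0)\ge e^{-\varepsilon c},\qquad |O_rx|\le1/\varepsilon\ \text{ on }|z|=r.$$

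Choose a majorant $F_1$ for the row $(H,f)$. We apply Lemma 2.3 to the row $H$ in $N$, with $X=O_rx$ and $A=1/\varepsilon$. Its hypotheses hold because $\hat HX=O_r\hat f$ and $|HX|\le|f|\le F_1$. We obtain functions $y_r\in N$ with
$$|y_r|\le K\varepsilon^{-1}F_1,\qquad y_r-O_rf\to0\ \text{ locally uniformly}.$$

Along a subsequence, $O_r$ converges locally uniformly to a function $O^\varepsilon$ with $|O^\varepsilon|\le1$ and $O^\varepsilon(0)\ge e^{-\varepsilon c}$. By (D), $O^\varepsilon f\in N$. As $\varepsilon\to0$, Montel's theorem and the maximum principle give $O^\varepsilon\to1$ locally uniformly. Applying (D) once more gives $f\in N$.

The $f_j$ have dense span in $M$. Therefore $M=[H_0]$, and Theorem A is proved. ∎

## 5. Proof of Theorem C

Suppose that $M$ has index one. By Theorem A, $M=[h]$ for some $h\ne0$. We perturb a polynomial approximation of $h$ by a term of high frequency, a device also used in [17]. An outer factor makes our perturbation small in norm. In this section, constants depend only on $p$ and $\alpha$.

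Given $\varepsilon>0$, choose a nonzero polynomial $q$ with $\|h-q\|<\varepsilon$. Let $O$ be the outer function with
$$|O(\zeta)|^p=\varepsilon^p+\int_{\mathbb D}\frac{\rho(z)}{|\zeta-z|^2}\,|h(z)-q(z)|^p\rho(z)^\alpha\,dA(z),\qquad\zeta\in\mathbb T.$$
Then $|O|\ge\varepsilon$ on $\mathbb D$ and $\|O\|_{H^p}^p\le2\varepsilon^p$. For $y\in H^p$, bounding $|y/O|^p$ by the Poisson integral of its boundary values gives
$$\|(h-q)y/O\|\le\|y\|_{H^p}.\tag{5.1}$$
In particular, $y\mapsto hy/O$ is bounded from $H^p$ to $A^p_\alpha$. It sends polynomials into $M$, so $hy/O\in M$ for all $y\in H^p$.

Put $c_j=j^{(1+\alpha)/p}$ and $Q_j=q+c_jz^jO$. Then $\|Q_j-h\|\le K\varepsilon$, and $Q_j\to q$ locally uniformly. For large $j$,
$$|Q_j|\ge c_j|O|/8\quad\text{on }1-1/j\le|z|<1.$$
So $Q_j$ has finitely many zeros. Let $Z_j$ be the subspace of functions vanishing at those zeros, with multiplicities.

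If $f\in Z_j$ and $\|f\|\le1$, then $y=Of/Q_j$ is holomorphic. Integrating over the annulus above, and using monotonicity of integral means, gives
$$\int_{\mathbb T}|y((1-1/j)\zeta)|^p\,dm(\zeta)\le K.$$
Thus every weak cluster point, as $j\to\infty$, of the unit balls of $Z_j$ has the form $qy/O$ with $\|y\|_{H^p}\le K$. By (5.1), it belongs to
$$\mathcal E_q=\{f:\ \|f\|\le1\text{ and }hf=qg\text{ for some }g\in M\text{ with }\|g\|\le K_1\},$$
where $K_1$ is independent of $\varepsilon$.

The unit ball of $A^p_\alpha$ is weakly compact and metrizable. Fix a metric for it. For large $j$, the unit ball of $Z_j$ lies within distance $\varepsilon$ of $\mathcal E_q$. For $\varepsilon=1/k$, let $I_k$ be such a $Z_j$, and let $q_k$ be the corresponding polynomial.

We have $\operatorname{dist}(h,I_k)\to0$. Since the $I_k$ are invariant and $M=[h]$, condition 1 follows.

For condition 2, weakly convergent sequences are bounded, so we may assume that $f$ is a weak subsequential limit of elements of the unit balls of $I_k$. Then $f$ is also a weak subsequential limit of functions $\tilde f_k\in\mathcal E_{q_k}$. Write $h\tilde f_k=q_kg_k$, with $g_k\in M$ and $\|g_k\|\le K_1$. Along a further subsequence, $g_k\to g\in M$ weakly. Taking pointwise limits gives $hf=hg$. Hence $f=g\in M$.

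Conversely, assume conditions 1 and 2. Choose $f\in M$ and $\lambda\in\mathbb D$ with $f(\lambda)=1$. Let $g\in M$ vanish at $\lambda$, and take $f_k,g_k\in I_k$ converging in norm to $f,g$. For large $k$ we have $f_k(\lambda)\ne0$, so
$$\frac{g_k-g_k(\lambda)f_k/f_k(\lambda)}{z-\lambda}\in I_k.$$
These functions converge in norm to $g/(z-\lambda)$, which therefore lies in $M$. Thus $(z-\lambda)M$ has codimension one in $M$. The proof of Lemma 2.2 shows that this codimension is independent of $\lambda$, so $M$ has index one. ∎

## References

1. A. Aleman, H. Hedenmalm, S. Richter, *Recent progress and open problems in the Bergman space*, Oper. Theory Adv. Appl. 156 (2005), 27–59.
2. A. Aleman, S. Richter, C. Sundberg, *Beurling's theorem for the Bergman space*, Acta Math. 177 (1996), 275–310.
3. C. Apostol, H. Bercovici, C. Foias, C. Pearcy, *Invariant subspaces, dilation theory, and the structure of the predual of a dual algebra*, J. Funct. Anal. 63 (1985), 369–404.
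4. B. Berndtsson, *Weighted estimates for $\bar\partial$ in domains in $\mathbb C$*, Duke Math. J. 66 (1992), 239–255.
5. S. Bradlow, *Special metrics and stability for holomorphic bundles with global sections*, J. Differential Geom. 33 (1991), 169–213.
6. M. Cowen, R. Douglas, *Complex geometry and operator theory*, Acta Math. 141 (1978), 187–261.
7. D. DeSantis, *Operator algebras generated by left invertibles*, arXiv preprint, September 2018.
8. S. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992), 89–122.
9. P. Duren, A. Schuster, *Bergman Spaces*, Amer. Math. Soc., 2004.
10. O. Forster, *Lectures on Riemann Surfaces*, Springer, 1981.
11. D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
12. H. Hedenmalm, B. Korenblum, K. Zhu, *Theory of Bergman Spaces*, Springer, 2000.
13. H. Hedenmalm, Y. Perdomo, *Mean value surfaces with prescribed curvature form*, J. Math. Pures Appl. 83 (2004), 1075–1107.
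14. H. Hedenmalm, K. Zhu, *On the failure of optimal factorization for certain weighted Bergman spaces*, Complex Variables 19 (1992), 165–176.
15. H. Hedenmalm, S. Richter, K. Seip, *Interpolating sequences and invariant subspaces of given index in the Bergman spaces*, J. Reine Angew. Math. 477 (1996), 13–30.
16. C. Horowitz, *Zeros of functions in the Bergman spaces*, Duke Math. J. 41 (1974), 693–710.
17. Z. Lin, Y. Lu, C. Zu, *Weak approximate spectral synthesis in radial weighted Bergman spaces and hyponormal weighted shifts*, arXiv:2611.39403.
18. Z. Lin, S. Xu, T. Yu, *The critical value for the Beurling-type theorem in weighted Bergman spaces*, arXiv:2609.36723.
19. D. Luecking, *Zero sequences for Bergman spaces*, Complex Variables 30 (1996), 345–362.
20. S. McCullough, S. Richter, *Bergman-type reproducing kernels, contractive divisors, and dilations*, J. Funct. Anal. 190 (2002), 447–480.
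21. S. Shimorin, *Approximate spectral synthesis in the Bergman space*, Duke Math. J. 101 (2000), 1–39.
22. S. Shimorin, *Wold-type decompositions and wandering subspaces for operators close to isometries*, J. Reine Angew. Math. 531 (2001), 147–189.
23. S. Shimorin, *On Beurling-type theorems in weighted $l^2$ and Bergman spaces*, Proc. Amer. Math. Soc. 131 (2003), 1777–1787.
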